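\documentclass[11pt]{amsart}
\usepackage{lmodern,amsmath,amssymb,hyperref}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Hl}{H_{\mathrm{lim}}}
\newcommand{\pp}{\subsection{\texorpdfstring{\!\!\!}{}}}

\begin{document}
\title{$P=W$ for all degenerations of projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the monodromy weight filtration of an arbitrary degeneration of projective manifolds is a perverse filtration, for the middle perversity on its Berkovich space. This extends to all weights Berkovich's description of weight zero. For a type III degeneration of hyper-K\"ahler manifolds, the identity already holds on the dual complex of any Kulikov model.
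\end{abstract}

\maketitle

\pp\label{setup}
Let $f:X\to\Delta^*$ be a smooth projective family of connected complex manifolds of dimension $n$, obtained by restricting an algebraic family over a curve to a small punctured disk. Cohomology has rational coefficients. We put $X^+=f^{-1}((0,\varepsilon])$ and regard the limiting mixed Hodge structure $\Hl^*$ as living on $H^*(X^+)$. Its weight filtration $W_\bullet \Hl^j$ is the monodromy weight filtration centered at $j$.

A \emph{model} is a projective semistable family $\CX\to\Delta$ extending the pullback of $f$ under some base change $t=s^e$. Models form a directed set under domination \cite{KKMS}, and each of them contains $X^+$ as the locus over small $s>0$. Let $B_\CX$ be the dual complex of the central fiber $X_0$. An open cell $\sigma\subset B_\CX$ corresponds to a connected closed stratum $Y_\sigma\subset X_0$ of dimension $n-\dim\sigma$. We write $Y_\sigma^\circ$ for the open stratum.

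In a chart where $s=z_0\cdots z_d$, the ratios $\log|z_i|/\log|s|$ are barycentric coordinates on a cell. They make $X^+\sqcup B_\CX$ a compact space, the hybrid space of the model \cite{BJ}. A morphism of models induces a map of hybrid spaces which is the identity on $X^+$. It sends each cell into a cell by an affine map with rational coefficients. The limit
\[
Z=\varprojlim_\CX B_\CX
\]
is the Berkovich space of $X$ over the completed field of Puiseux series \cite{KS,BJ}. The inclusions $u:X^+\to X^+\sqcup Z$ and $v:Z\to X^+\sqcup Z$ define a complex of nearby cycles
\[
K=v^*Ru_*\BQ,\qquad H^*(Z,K)=\Hl^*.
\]

\pp
For $b\in B_\CX$, let $\rk(b)$ be the dimension of the smallest rational affine subspace of its cell that contains $b$. For $x=(x_\CX)\in Z$, the integers $\rk(x_\CX)\leq n$ are nondecreasing in $\CX$, and we call their maximum $\rk(x)$. It is the rational rank of the value group of $x$ modulo that of the ground field.

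For $k\in\frac12\BZ$, let $D^{\leq k}(Z)$ consist of the bounded complexes of sheaves $A$ with
\begin{equation}\label{support}
\mathcal H^j(A)_x=0\quad\text{whenever}\quad j>k+\frac{n-\rk(x)}2 .
\end{equation}
This is the support condition of the middle perversity, with $n-\rk(x)$ playing the role of the real codimension. We define $P_kH^*(Z,K)$ to be the sum of the images of $H^*(Z,A)$ under all morphisms $A\to K$ with $A\in D^{\leq k}(Z)$. Neither the monodromy nor Hodge theory enters this definition. Our main result is the following.

\subsection{Theorem}\label{A}
--- \emph{For every family $f$ and every $k\in\frac12\BZ$, we have}
\begin{equation}\label{PW}
P_kH^*(Z,K)=W_{2k}\Hl^* .
\end{equation}
\emph{More precisely, there is a distinguished triangle $K_{\leq k}\to K\to K_{>k}$ such that $K_{\leq k}\in D^{\leq k}(Z)$ and $\mathrm{Hom}(A,K_{>k})=0$ for all $A\in D^{\leq k}(Z)$. The map $H^*(Z,K_{\leq k})\to \Hl^*$ is injective with image $W_{2k}\Hl^*$.}

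\pp\label{finite}
It is natural to ask when a single dual complex can replace $Z$. For this question we also allow \emph{orbifold models}. These are smooth Deligne--Mumford stacks $\CX$, proper over the base curve and agreeing with the family away from $s=0$, whose central fiber is reduced with smooth components crossing normally. They need not be projective. The hybrid space of $\CX$ defines nearby cycles $K_\CX$ on $B=B_\CX$, as in \ref{setup}.

Call a bounded complex $F$ on $B$ \emph{cellular} if its cohomology sheaves are constant of finite rank on each cell $i_\sigma:\sigma\to B$. For such $F$, set
\begin{align*}
F\in D^{\leq k}(B)&\iff \mathcal H^j(i_\sigma^*F)=0\ \text{ for all $\sigma$ and } j>k+\tfrac12(n-\dim\sigma),\\
F\in D^{\geq k}(B)&\iff \mathcal H^j(i_\sigma^!F)=0\ \text{ for all $\sigma$ and } j<k+\tfrac12(n-\dim\sigma).
\end{align*}
Each pair $(D^{\leq k},D^{\geq k+1/2})$ is a $t$-structure by gluing \cite{BBD}. Up to a shift, together they form Kashiwara's self-dual $t$-structure \cite{Kas}. We call $F$ \emph{perverse of degree $k$} if it lies in $D^{\leq k}\cap D^{\geq k}$. The truncations $\tau_{\leq k}$ define a filtration $P_\bullet H^*(B,K_\CX)$. On the base of a holomorphic Lagrangian fibration of an $n$-fold, the same inequalities give the usual perverse filtration, indexed as in \cite{SY,HLSY}.

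Finally, we say that a smooth variety or orbifold $U$ of dimension $c$ is \emph{balanced} if
\begin{equation}\label{bal}
H^b(U)\ \text{has weights}\ \geq 2b-c\quad\text{for all } b.
\end{equation}
A smooth affine variety is balanced, since $H^b(U)$ has weights $\geq b$ and vanishes for $b>c$.

\subsection{Theorem}\label{B}
--- \emph{For every model or orbifold model $\CX$, there is a decomposition into cellular complexes}
\[
K_\CX\simeq\bigoplus_{w\geq0} K_{\CX,w},\qquad W_l\Hl^*=\bigoplus_{w\leq l}H^*(B_\CX,K_{\CX,w}).
\]
\emph{The summands $K_{\CX,w}$ are all perverse of degree $w/2$ if and only if all open strata $Y_\sigma^\circ$ are balanced. In that case $P_kH^*(B_\CX,K_\CX)=W_{2k}\Hl^*$ for all $k\in\frac12\BZ$.}

\medskip
Some condition is needed: if $X_0$ is smooth, then $B_\CX$ is a point and $\Hl^j$ sits in perverse degree $j-n/2$. For hyper-K\"ahler manifolds, the symplectic form supplies the condition. By a \emph{Kulikov model} we mean an orbifold model with trivial canonical bundle. Type III means maximally unipotent monodromy, as in \cite{KLSV}.

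\subsection{Theorem}\label{C}
--- \emph{Let $\CX$ be a Kulikov model of a type III degeneration of hyper-K\"ahler manifolds. Then every open stratum is balanced and has Hodge--Tate cohomology. Hence $K_\CX$ is a direct sum of perverse complexes of integral degrees, and for $k\in\BZ$,}
\[
P_kH^*(B_\CX,K_\CX)=W_{2k}\Hl^*=W_{2k+1}\Hl^* .
\]

\pp
The $P=W$ phenomenon was discovered for Hitchin systems by de Cataldo, Hausel, and Migliorini \cite{dCHM}. Our starting point is its compact version, due to Harder, Li, Shen, and Yin \cite{HLSY}. Given a Lagrangian fibration of a hyper-K\"ahler manifold, they use the Looijenga--Lunts--Verbitsky algebra and the Torelli theorem to find a type III degeneration whose weight filtration is the given perverse filtration. Here we start from the degeneration. Theorem \ref{A} shows that its weight filtration is always perverse, with no hypothesis on the canonical bundle, the monodromy, or the Hodge types. Theorem \ref{C} shows what the symplectic form adds: the Berkovich space can be replaced by the base of the non-archimedean SYZ fibration of \cite{KS,NXY}.

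The closest precedent for Theorem \ref{A} is Berkovich's theorem $W_0\Hl^*=H^*(Z,\BQ)$ \cite{Ber}; see also \cite{HK}. At the other end, Harder \cite{Har1} described the top weight by means of tori. A comparison of all weights with the Leray filtration of a torus fibration was proposed by Gross \cite{Gro} for Calabi--Yau manifolds. Results of this kind are known for smooth tropical limits \cite{IKMZ} and for certain toric degenerations \cite{GS}. Zhang \cite{Zha} proved a non-holomorphic $P=W$ identity for some cluster threefolds. Liu \cite{Liu} decomposed the de Rham cohomology sheaves of Berkovich spaces by weight, and the idea of relating weights to dimensions of supports goes back to McCrory \cite{McC}. We know of no earlier description of all weights on $Z$ for a general degeneration.

We do not construct holomorphic Lagrangian fibrations, and we do not reprove the theorem of \cite{HLSY}. The existence of a Kulikov model is a hypothesis of Theorem \ref{C}. Theorem \ref{A} is unconditional.

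\pp
We record some consequences. The proof gives $K_{\leq0}=\BQ_Z$, so the case $k=0$ of \eqref{PW} is Berkovich's theorem. The perverse filtration on $H^*(Z,K)$ is multiplicative, because the weight filtration is. If $\Hl^*$ is Hodge--Tate, then
\[
\dim\Gr^P_pH^{p+q}(Z,K)=h^{p,q}(X_t).
\]
This is the ``Perverse $=$ Hodge'' identity of Shen and Yin \cite{SY}, now for any manifold with such a degeneration. Half-integers account for odd weights. For curves, the piece of degree $1/2$ is a skyscraper sheaf placed in cohomological degree one at the points of $Z$ of positive genus.

\pp\label{cell}
We turn to the proofs, beginning with Theorem \ref{B}. Fix a model or orbifold model $\CX$, put $B=B_\CX$, and let $\Psi$ be the usual complex of nearby cycles on $X_0$, taken along $s>0$. For orbifolds we work on coarse spaces. We first compute $K_\CX$, using a construction in the spirit of A'Campo \cite{AC}.

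The boundary of $X^+$ in $\CX\times(X^+\sqcup B)$ is
\[
\Gamma=\bigcup_\sigma Y_\sigma\times\overline\sigma\ \subset\ X_0\times B .
\]
Let $p:\Gamma\to X_0$ and $q:\Gamma\to B$ be the projections. Near $(y,b)\in\Gamma$, write $s=z_0\cdots z_d$ and $\ell_i=-\log|z_i|$. A basic neighborhood of $y$ meets $X^+$ in the product of a ball, the torus $\{\sum\arg z_i=0\}$, and the convex set $\{\ell_i>R\}$. A basic neighborhood of $(y,b)$ imposes the further inequalities
\[
\Big|\ell_i-b_i\sum_j\ell_j\Big|<\delta\sum_j\ell_j ,
\]
which cut out a nonempty convex subset. The two neighborhoods thus have the same cohomology, and the nearby cycles on $\Gamma$ are $p^*\Psi$. In an orbifold chart we take invariants under the local group. This group acts on the torus by translations, hence trivially on its cohomology.

Proper base change gives $K_\CX=Rq_*p^*\Psi$. The fiber of $q$ over a point of $\sigma$ is $Y_\sigma$, and $p$ maps the preimage of the open star of $\sigma$ into $Y_\sigma$. Hence $K_\CX$ is the cellular complex attached to the diagram of restriction maps
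\begin{equation}\label{diagram}
\sigma\longmapsto R\Gamma(Y_\sigma,\Psi)
\end{equation}
on the poset of cells.

Let $S\subset B$ be an open union of cells, and put $Y_S=\bigcup_{\sigma\subset S}Y_\sigma$. For $y\in Y_S$, the poset of cells $\sigma\subset S$ with $y\in Y_\sigma$ has a greatest element. Therefore
\begin{equation}\label{sections}
R\Gamma(S,K_\CX)=\operatorname*{holim}_{\sigma\subset S}R\Gamma(Y_\sigma,\Psi)=R\Gamma(Y_S,\Psi).
\end{equation}

\pp\label{weights}
The complex $\Psi$ underlies a complex of mixed Hodge modules, and its cohomology is the limiting mixed Hodge structure \cite{Sai}. The operations on mixed Hodge modules exist at the level of derived $\infty$-categories, on varieties and on stacks \cite{Tub}. So \eqref{diagram} lifts to a diagram in the derived $\infty$-category of mixed Hodge structures, and \eqref{sections} holds there as well.

The functors $\Gr^W_w$ are exact on mixed Hodge structures. Moreover, the forgetful functor to vector spaces is isomorphic to $\bigoplus_w\Gr^W_w$, compatibly with $W_\bullet$. Over $\BC$ this is Deligne's splitting, and for the statement over $\BQ$ see \cite[Section 4]{CH}. Applying this to \eqref{diagram}, we obtain $K_\CX\simeq\bigoplus_wK_{\CX,w}$ with
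\begin{equation}\label{gr}
H^j(S,K_{\CX,w})=\Gr^W_wH^j(Y_S,\Psi).
\end{equation}
For $S=B$, the resulting grading splits the weight filtration of $\Hl^*$.

Take for $S$ the open star of $\sigma$. For any cellular $F$, the stalk of $i_\sigma^*F$ is $R\Gamma(S,F)$, and the stalk of $i_\sigma^!F$ is the relative cohomology of $(S,S\smallsetminus\sigma)$. Here $Y_S=Y_\sigma$ and $Y_{S\smallsetminus\sigma}=Y_\sigma\smallsetminus Y_\sigma^\circ$. So the stalks are
\begin{equation}\label{stalks}
\mathcal H^j(i_\sigma^*K_{\CX,w})=\Gr^W_wH^j(Y_\sigma,\Psi),\qquad
\mathcal H^j(i_\sigma^!K_{\CX,w})=\Gr^W_wH^j_c(Y_\sigma^\circ,\Psi).
\end{equation}

\pp
Put $d=\dim\sigma$, $c=n-d$, and $U=Y_\sigma^\circ$. We use two standard local properties of $\Psi$ \cite{Ste1,Ste2}. First, $\mathcal H^a(\Psi)|_U$ is constant, with Hodge structure $\bigwedge^a\big(\BQ(-1)^d\big)$. Second, $\Psi|_{Y_\sigma}$ is the derived direct image of $\Psi|_U$. Indeed, at a point lying on $d'$ further components, both complexes compute the cohomology of the same torus of dimension $d+d'$. We obtain spectral sequences of mixed Hodge structures
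\begin{align}
H^b(U)\otimes\textstyle\bigwedge^a\big(\BQ(-1)^d\big)&\Longrightarrow H^{a+b}(Y_\sigma,\Psi),\label{ss}\\
H^b_c(U)\otimes\textstyle\bigwedge^a\big(\BQ(-1)^d\big)&\Longrightarrow H_c^{a+b}(U,\Psi).\notag
\end{align}
In particular there are no negative weights, and $K_{\CX,0}=\BQ_B$.

A class of weight $w_0$ in $H^b(U)$ or $H_c^b(U)$ contributes in degree $j=a+b$ and weight $w=w_0+2a$, so that
\[
j-\frac w2=b-\frac{w_0}2 .
\]
Suppose that $U$ is balanced. Then this number is at most $c/2$ for $H^*(U)$. By Poincar\'e duality, $H^b_c(U)$ has weights $\leq2b-c$, so the number is at least $c/2$ for $H_c^*(U)$. By \eqref{stalks}, these are the two conditions along $\sigma$ for $K_{\CX,w}$ to be perverse of degree $w/2$.

Conversely, choose $(b,w_0)$ with $\Gr^W_{w_0}H^b(U)\neq0$ and $b-w_0/2$ maximal. Consider its contribution to the top row $a=d$ of \eqref{ss}. No differential reaches this row. No differential leaves the chosen term, because differentials raise $j-w/2$ by one. The term survives, and perversity forces $b-w_0/2\leq c/2$.

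When all open strata are balanced, we conclude that
\begin{equation}\label{trunc}
\tau_{\leq k}K_\CX=\bigoplus_{w\leq2k}K_{\CX,w}.
\end{equation}
This proves Theorem \ref{B}.\qed

\subsection{Lemma}\label{cofinal}
--- \emph{Every model is dominated by a model whose open strata are all affine.}

\begin{proof}
Let $Y$ be a component of the central fiber of a model, and let $H$ be a smooth divisor transverse to all strata. Blow up $Y\cap H$. Locally, $s=z_0\cdots z_d$ and the center is $z_0=h=0$. The two charts $z_0=z_0'h$ and $h=h'z_0$ show that the result is again semistable, and that the strict transform of $H$ is again transverse to the strata. An open stratum not contained in $Y$ is unchanged. An open stratum $U\subset Y$ is replaced by $U\smallsetminus H$, by $U\cap H$, and by an $\mathbb A^1$-bundle over $U\cap H$. Each of these is affine over $U$.

Now fix a model $\CX$ and a relatively very ample line bundle on it. Let $H_0$ be the divisor of a general section. Perform the above blow-up successively for all components of $X_0$, using strict transforms. Afterwards, every open stratum either maps into $H_0$ or has image disjoint from $H_0$. Indeed, a stratum inside an exceptional divisor maps into $H_0$. Any other stratum lies in an original component, and was separated from $H_0$ when that component was treated.

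Repeat this round with the pullbacks of further general divisors $H_1,\dots,H_n$ of the same linear system, each time using all the current components. Transversality holds by Bertini's theorem. In the end, each open stratum $U$ is affine over $X_0$, and for each $i$ its image is either contained in $H_i$ or disjoint from $H_i$. As $X_0\cap H_0\cap\dots\cap H_n=\emptyset$, the image lies in one of the affine schemes $X_0\smallsetminus H_i$. So $U$ is affine.
\end{proof}

\pp\label{limit}
We now prove Theorem \ref{A}. By Lemma \ref{cofinal}, we may let $\CX$ range over the models with affine open strata, for which \eqref{trunc} holds. Let $r_\CX:Z\to B_\CX$ be the projection. Proper base change gives $Rr_{\CX*}K=K_\CX$.

Consider a morphism $g:\CX'\to\CX$ of such models, with induced map $r:B_{\CX'}\to B_\CX$. We claim that
\begin{equation}\label{push}
Rr_*K_{\CX',w}\ \text{ is perverse of degree }\ w/2 .
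\end{equation}
This complex is a direct summand of $Rr_*K_{\CX'}=K_\CX$, so it is cellular. If $S\subset B_\CX$ is an open union of cells, then so is $r^{-1}(S)$, and the corresponding union of strata is $g^{-1}(Y_S)$. The computation in \ref{weights} shows that the stalks and costalks of $Rr_*K_{\CX',w}$ along $\sigma$ are
\[
\Gr^W_wH^*\big(g^{-1}(Y_\sigma),\Psi'\big),\qquad \Gr^W_wH^*_c\big(g^{-1}(Y_\sigma^\circ),\Psi'\big).
\]
Nearby cycles commute with proper direct images and are unchanged by ramified base change. Thus $Rg_*\Psi'\simeq\Psi$ as complexes of mixed Hodge modules, and these groups are isomorphic to the groups in \eqref{stalks}. This proves \eqref{push}.

It follows that $Rr_*$ carries the triangle $\tau_{\leq k}K_{\CX'}\to K_{\CX'}\to\tau_{>k}K_{\CX'}$ to the corresponding triangle for $K_\CX$. In the derived $\infty$-category, the truncation triangles of a given object form a contractible space. A limit of contractible spaces is contractible, so these triangles can be chosen coherently in $\CX$. We define
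\[
K_{\leq k}=\varinjlim_\CX r_\CX^*\tau_{\leq k}K_\CX,\qquad K_{>k}=\varinjlim_\CX r_\CX^*\tau_{>k}K_\CX .
\]
All complexes here have cohomology in degrees $0,\dots,n$, by \eqref{ss}. Sheaf cohomology is continuous for inverse limits of compact Hausdorff spaces. Hence $K=\varinjlim r_\CX^*K_\CX$, we obtain a triangle $K_{\leq k}\to K\to K_{>k}$, and
\begin{equation}\label{down}
Rr_{\CX*}K_{\leq k}=\tau_{\leq k}K_\CX,\qquad Rr_{\CX*}K_{>k}=\tau_{>k}K_\CX .
\end{equation}
By \eqref{trunc}, $H^*(Z,K_{\leq k})$ maps isomorphically onto $W_{2k}\Hl^*$.

The stalk of $K_{\leq k}$ at $x$ is the direct limit of the stalks of $\tau_{\leq k}K_\CX$ at $x_\CX$. For $\CX$ large, the cell containing $x_\CX$ has dimension at least $\rk(x)$. So $K_{\leq k}$ satisfies \eqref{support}.

\pp
It remains to show that $\mathrm{Hom}(A,K_{>k})=0$ for $A\in D^{\leq k}(Z)$. This implies that every morphism $A\to K$ factors through $K_{\leq k}$, and \eqref{PW} follows. Note that $A$ is not assumed to be constructible in any sense.

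By d\'evissage we may take $A=F[-j]$. Here $F$ is a sheaf whose stalks vanish outside the set $Z_d=\{\rk\leq d\}$, with $d=n-2(j-k)$. We prove that
\begin{equation}\label{ext}
\mathrm{Ext}^i(F,K_{>k})=0\quad\text{for all } i\leq j .
\end{equation}

Let $\alpha$ be a section of $F$ near $x$, and let $V$ be an open neighborhood of $x$ whose closure lies in the domain of $\alpha$. The sets $C=\mathrm{supp}(\alpha)\cap\overline V$ and $C'=C\smallsetminus V$ are compact subsets of $Z_d$, and $\alpha$ defines a morphism $\BQ_{C\smallsetminus C'}\to F$. So $F$ is a quotient of a direct sum of such sheaves. The kernel again has its stalks in $Z_d$, and we obtain a left resolution of $F$ by such sums. It therefore suffices to prove \eqref{ext} for $F=\BQ_{C\smallsetminus C'}$.

Put $T_\CX=r_\CX(C)\smallsetminus r_\CX(C')$. A compact subset of $Z$ is the intersection of the preimages of its projections, so $F=\varinjlim r_\CX^*\BQ_{T_\CX}$. By adjunction and \eqref{down},
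\[
R\mathrm{Hom}(F,K_{>k})=R\varprojlim_\CX R\mathrm{Hom}\big(\BQ_{T_\CX},\tau_{>k}K_\CX\big).
\]
Derived limits preserve vanishing in degrees $\leq j$, so we may work on a single $B_\CX$. Filtering by cells, we may also replace $T_\CX$ by $T=T_\CX\cap\sigma$. Let $e=\dim\sigma$.

All points of $T$ have rank at most $d$. Hence $T$ lies in a countable union of affine subspaces of dimension at most $d$. By the countable sum theorem of dimension theory, the locally compact set $T$ has dimension at most $\min(d,e)$. Poincar\'e duality on $\sigma$ gives
\[
R\mathrm{Hom}_\sigma(\BQ_T,\BQ)=R\Gamma_c(T,\BQ)^\vee[-e],
\]
which lies in degrees $\geq e-\min(d,e)\geq(e-d)/2$. The complex $i_\sigma^!\tau_{>k}K_\CX$ has constant cohomology sheaves, in degrees $>k+(n-e)/2$. Thus $R\mathrm{Hom}(\BQ_T,\tau_{>k}K_\CX)$ lies in degrees greater than
\[
k+\frac{n-e}2+\frac{e-d}2=j .
\]
This proves \eqref{ext}, and with it Theorem \ref{A}.\qed

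\pp\label{form}
The rest of the note proves Theorem \ref{C}. Let $n=2m$ and let $\CX$ be a Kulikov model. We use Deligne's logarithmic description of the Hodge filtration \cite{Del}, which holds for orbifolds as well \cite{Ste2}, and his functorial bigrading $I^{a,b}$.

Let $\omega$ generate the rank one module of relative logarithmic $2$-forms on $\CX$. The modules of relative logarithmic forms do not depend on the model and commute with base change. They are the top Hodge bundles of the canonical extensions \cite{Ste1}. So $\omega$ specializes to a nonzero class in $\Hl^2\otimes\BC$. The $m$-th power of this class is nonzero, because $\mathrm{Sym}^mH^2\to H^{2m}$ is injective on a hyper-K\"ahler manifold \cite{Ver}. Hence $\omega^m$ generates the module of relative logarithmic $n$-forms. As the canonical bundle is trivial, $\omega$ is nondegenerate on $\Omega^1_{\CX/\Delta}(\log X_0)$.

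Next we check that every $Y_\sigma$ contains a zero-dimensional stratum. Let $c=\dim Y_\sigma$. By adjunction, the logarithmic canonical bundle of $Y_\sigma$ is trivial. So $F^cH^c(Y_\sigma^\circ,\BC)$ is a line, and it equals $I^{c,b}$ for a single $b$. The residue along a boundary component is a morphism of mixed Hodge structures of type $(-1,-1)$, and it does not vanish on this line. Since $B_\CX$ is connected, $c-b$ is independent of $\sigma$. In type III we have $H^n(B_\CX,\BQ)=W_0\Hl^n\neq0$, so some stratum has $c=b=0$. Hence $b=c$ for every $\sigma$. Thus $\Gr^W_{2c}H^c(Y_\sigma^\circ)\neq0$, which requires a zero-dimensional stratum.

\pp
Fix $Y=Y_\sigma$ of dimension $c=n-d$, with open stratum $U$ and boundary $D$. Choose a component of $X_0$ containing $Y$. The normal bundle of $Y$ in this component is a sum of line bundles $N_1\oplus\dots\oplus N_d$. Let $E\to U$ be the associated $(\BC^*)^d$-bundle. We compactify it by the fiber product $\pi:\overline E\to Y$ of the bundles $\mathbb P(N_i\oplus\CO)$.

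Put $\CE=\Omega^1_{\CX/\Delta}(\log X_0)|_Y$. Residues give an exact sequence
\begin{equation}\label{res}
0\to\Omega^1_Y(\log D)\to\CE\to\CO_Y^{\,d}\to0 .
\end{equation}
Matching $d\log z_i$ with the logarithmic differential of the fiber coordinate of $N_i$ identifies $\pi^*\CE$ with the logarithmic cotangent bundle of $\overline E$. As $R\pi_*\CO=\CO$, we obtain
\begin{equation}\label{hodge}
\Gr_F^pH^{p+q}(E,\BC)=H^q\big(Y,\textstyle\bigwedge^p\CE\big),
\end{equation}
compatibly with products.

We show that $H^*(E)$ is Hodge--Tate, following the argument of Harder \cite{Har2} for log symplectic pairs. The form $\omega$ restricts to an element of
\[
H^0\big(Y,\textstyle\bigwedge^2\CE\big)=F^2H^2(E,\BC)=I^{2,0}\oplus I^{2,1}\oplus I^{2,2}.
\]
Let $\eta$ be its component in $I^{2,2}$. The boundary of $\overline E$ has a zero-dimensional stratum, so the residue argument of \ref{form} shows that the line $F^nH^n(E,\BC)$ has type $(n,n)$. Comparing types gives $\eta^m=\omega^m$, and $\eta$ is nondegenerate. By \eqref{hodge}, cup product with $\eta^l$ gives isomorphisms
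\[
I^{m-l,\,b}H^j(E)\xrightarrow{\ \sim\ }I^{m+l,\,b+2l}H^{j+2l}(E)\qquad(l\geq0).
\]
Fix $\delta$, and consider the types $(a,b)$ with $b-a=\delta$ that occur in $H^*(E)$, counted with multiplicity. The isomorphisms show that the average of $a$ is $m$. Applying this to $-\delta$ and using Hodge symmetry, we see that the average of $b$ is also $m$. So only $\delta=0$ occurs.

For a $\BC^*$-bundle $E'\to E''$, there is a Gysin sequence
\[
H^{j-2}(E'')(-1)\to H^j(E'')\to H^j(E').
\]
By induction on $j$, if $H^*(E')$ is Hodge--Tate then so is $H^*(E'')$. Applying this $d$ times, we find that $H^*(U)$ is Hodge--Tate.

\pp
For both $E$ and $U$, the piece $\Gr_F^pH^{p+q}$ therefore has weight $2p$. By smoothness, it can be nonzero only if $p\geq q$.

Let $q$ be the largest integer such that $H^q(Y,\Omega^p_Y(\log D))\neq0$ for some $p$, and fix such a $p$. Then $q\leq p$. By \eqref{res} there is a surjection
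\[
\textstyle\bigwedge^{p+d}\CE\to\Omega^p_Y(\log D),
\]
whose kernel is an iterated extension of sheaves $\Omega^{p'}_Y(\log D)$. This kernel has no $H^{q+1}$, by the choice of $q$. Hence $H^q(Y,\bigwedge^{p+d}\CE)\neq0$. The symplectic form identifies $\bigwedge^{p+d}\CE$ with $\bigwedge^{n-p-d}\CE=\bigwedge^{c-p}\CE$. So \eqref{hodge} gives $q\leq c-p$, and adding the two inequalities yields
\[
2q\leq c .
\]
Every nonzero piece $\Gr_F^{p'}H^b(U)$ thus has $b-p'\leq c/2$, that is, weight $2p'\geq2b-c$. So $U$ is balanced. Only even weights occur in \eqref{ss}, whence $K_{\CX,w}=0$ for odd $w$. Theorem \ref{C} now follows from Theorem \ref{B}.\qed

\end{document}
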